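# Nielsen realisation for odd primes: the metastable range and hyperbolic counterexamples

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Throughout, $M$ is a closed oriented aspherical topological manifold of dimension $d\ge 6$ with word-hyperbolic fundamental group $\pi$, and $G\subset\mathrm{Out}(\pi)$ has odd prime order $p$. The Nielsen realisation problem asks whether $G$ is induced by an action of $G$ on $M$ by homeomorphisms.

Since $\pi$ has trivial centre, $G$ determines an extension $1\to\pi\to\Gamma\to G\to1$, and hence a homotopy coherent action on $M$. Let $T$ be the $\Gamma$-set of subgroups of order $p$ in $\Gamma$, and let $T_0$ represent its finitely many orbits. For $s\in T$, let $N_s$ be the normaliser of $s$ and put $W_s=N_s\cap\pi$. Homotopy fixed points are sections of $B\Gamma\to BG$, so
$$M^{hG}\simeq\coprod_{s\in T_0}BW_s .$$
An action realising $G$ is *Borel* if $M^G\to M^{hG}$ is a weak equivalence.

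### Previous results

Davis and Lück [DL] constructed realisations with discrete fixed sets. If $T$ is empty, a free realisation exists (see [DL, §1]), so we assume $T\neq\emptyset$. The best result for fixed sets of positive dimension builds on [KK] and is the following.

**Theorem (Kremer [Kr]).** *If $M^{hG}$ is homotopy equivalent to a closed PL manifold of dimension at most $(d-2)/2$, then $G$ is realised by a Borel action.*

Block and Weinberger [BW] found non-realisable groups of order two for aspherical manifolds with centreless fundamental group. Davis and Lück record that no counterexample was known with $\pi$ hyperbolic.

### New results

Fix a homotopy equivalence $M^{hG}\simeq L=\coprod_{T_0}L_s$, where $L_s$ is a closed ENR homology manifold, for example any closed topological manifold. Put $k_s=\dim L_s$ and $k=\max k_s$, and extend the notation to all $s\in T$ by conjugation. For distinct $s,t\in T$ we define in §2 a linking invariant
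$$\lambda(s,t)\in\pi^S_{k_s+k_t-d}$$
in the stable homotopy groups of spheres. It depends only on the extension and is defined up to sign. In degree zero it is the intersection number of $\widetilde L_s$ and $\widetilde L_t$ in $\widetilde M$.

**Theorem A.** *If $k\le(2d-4)/3$, the following are equivalent.*

- (a) *$G$ is realised by an action with fixed set $L$, for which $M^G\to M^{hG}$ is the given equivalence.*
- (b) *$G$ is realised by a Borel action.*
- (c) *The map $L\simeq M^{hG}\to M$ is homotopic to an injective map.*
- (d) *All $\lambda(s,t)$ vanish.*

**Theorem B.** *For arbitrary $k$, if $G$ is realised by any action, then every $\lambda(s,t)$ has finite order prime to $p$.*

**Corollary.**

1. *If $k<d/2$, then $G$ is realised by a Borel action.*
2. *If $k=d/2\geq 4$, then $G$ is realisable if and only if the integers $\lambda(s,t)$ vanish.*
3. *If all components of $L$ have dimension $k\le(2d-4)/3$ and $\pi^S_{2k-d}=0$ (for example $2k-d=4,5,12$), then $G$ is realised by a Borel action.*

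Part (1) already contains Kremer's theorem, without the PL hypothesis and with a better bound. That bound is optimal.

**Theorem C.** *For every odd prime $p$ and every $d\ge8$ divisible by $4$, there are $M$ and $G$ as above such that $M^{hG}$ is homotopy equivalent to a closed PL manifold of dimension $d/2$, but no action realises $G$. The hyperbolic group $\Gamma$ acts properly and cocompactly on no contractible manifold without boundary.*

Thus both the Nielsen Realization Question and the Manifold Model Question of [DL] have negative answers for hyperbolic groups.

The actions in Theorem A are not claimed to be locally linear. We do not decide whether non-Borel realisations exist when the invariants are nonzero of order prime to $p$.

### Sources of the methods

The plan for (d)⇒(a) is Kremer's: construct a Poincaré complement, make it a manifold, and attach the fixed set. The first and third steps (§3 and §5) need new arguments, while §4 follows [Kr] and [DL]. The invariant $\lambda$ is in the spirit of Klein–Williams [KW]. Lemma 3.5 adapts classical metastable desuspension (compare [Kl2]). The examples combine Shirokova's idea of linking fixed sets (see [We]) with the gluing of hyperbolized pieces used in [BW].

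## 2. The linking invariants

**Lemma 2.1.**

1. *$N_s=W_s\times s$.*
2. *Every virtually cyclic subgroup of $\Gamma$ is isomorphic to $1$, $C_p$, $\mathbb Z$ or $\mathbb Z\times C_p$.*
3. *$\Gamma$ acts freely on the two-element subsets of $T$.*

*Proof.* Finite subgroups of $\Gamma$ inject into $G$. So $W_s$ and $s$ are complementary normal subgroups of $N_s$, which proves (1). There are no elements of even order, so an infinite virtually cyclic subgroup is a semidirect product of a finite group by $\mathbb Z$. Now (1) gives (2).

Suppose $\gamma\ne1$ normalises, and hence centralises, both $s$ and $t$. If $\gamma$ has finite order, it lies in $s\cap t$. Otherwise its centraliser is virtually cyclic, because $\Gamma$ is hyperbolic, and contains $s$ and $t$. In both cases $s=t$. An element interchanging two distinct subgroups would therefore have order two, which is impossible. ∎

### Conventions

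A space or spectrum with an action of $H$ is a functor on $BH$. Write $\mathbb S[X]=\Sigma^\infty_+X$ and $\overline X=\mathrm{fib}(\mathbb S[X]\to\mathbb S)$. A spectrum is *$n$-connective* if its homotopy vanishes below degree $n$.

Call a $G$-spectrum *negligible* if it is a finite extension of spectra induced from the trivial group. For such a spectrum the norm $\mathrm{Nm}\colon B_{hG}\to B^{hG}$ is an equivalence.

Let $D\simeq S^{-d}$ be the Spivak fibration of $M$, viewed as a $\pi$-spectrum, and let $[M]\in\pi_0D_{h\pi}$ be the fundamental class. This pair is unique up to contractible choice ([Kl1], [NS, §I.4]). Hence $D$ is a $\Gamma$-spectrum and $[M]$ is a homotopy $G$-fixed point. Similarly, let $D_s\simeq S^{-k_s}$ and $[L_s]$ be the Spivak data of $L_s$, with $s$ acting trivially. Each $L_s$ has the homotopy type of a finite complex by West's theorem.

Put
$$E_s=D^{-1}\otimes D_s\simeq S^{d-k_s},\qquad E=\bigoplus_{s\in T_0}\mathrm{Ind}_{N_s}^\Gamma E_s=\bigoplus_{t\in T}E_t .$$
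For a $\Gamma$-spectrum or an $N_s$-spectrum $B$, respectively, define $G$-spectra
$$\mathsf H(B)=(D\otimes B)_{h\pi},\qquad \mathsf H_s(B)=(D\otimes B)_{hW_s}.$$
Poincaré duality gives equivalences of $G$-spectra
$$\cap[M]\colon B^{h\pi}\simeq\mathsf H(B),\qquad \cap[L_s]\colon B^{hW_s}\simeq\mathsf H_s(E_s\otimes B).\tag{2.1}$$

### Definition of $\lambda$

We have $\mathsf H(E)=\bigoplus_{T_0}\mathsf H_s(E_s)$. So there is a $\Gamma$-map $\sigma\colon\mathbb S\to E$, unique up to homotopy, with
$$\sigma\cap[M]=\sum_{s\in T_0}[L_s]\in\pi_0\mathsf H(E)^{hG}.$$
As an $N_s$-spectrum, $E=E_s\oplus E'_s$ with $E'_s=\bigoplus_{t\ne s}E_t$. Write $\sigma=(e_s,\sigma'_s)$ accordingly. By Lemma 2.1, $E'_s$ is induced from the trivial subgroup of $N_s$. Define the $\lambda(s,t)$ to be the coordinates of
$$\sigma'_s\cap[L_s]\in\pi_0(D_s\otimes E'_s)_{hW_s}=\bigoplus_{t\in W_s\backslash(T-\{s\})}\pi^S_{k_s+k_t-d}.$$
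In degree zero, the Hurewicz map identifies $\lambda(s,t)$ with the homological intersection number.

The $G$-spectrum $(E'_s)^{hW_s}\simeq(D_s\otimes E'_s)_{hW_s}$ is induced. So $\pi_0(E'_s)^{hN_s}\to\pi_0(E'_s)^{hW_s}$ is injective, and we obtain:

**(2.2)** *If all $\lambda(s,t)$ vanish, then each $\sigma'_s$ is $N_s$-equivariantly null.*

### Proof of Theorem B, and of (b)⇒(d) and (c)⇒(d)

In each case there is a $\pi$-equivariant, locally finite family of disjoint closed sets $\widetilde\Phi_s\subset\widetilde M$ indexed by $T$. For an action, take the fixed sets of the lifted $\Gamma$-action. For an injection $L\to M$, take the components of the preimage of $L$.

Choose disjoint open neighbourhoods $\widetilde U_s$ equivariantly. The sets $U_s=\widetilde U_s/W_s$, for $s\in T_0$, are disjoint open subsets of $M$, and they come with maps $U_s\to BW_s$.

Put $\Lambda=\mathbb S$ in cases (b) and (c). For Theorem B, let $\Lambda$ be the Moore spectrum $\mathbb S/p^n$. We claim that $[L_s]$, taken with coefficients in $\Lambda$, comes from the $(D_s\otimes\Lambda)$-homology of $U_s$. In cases (b) and (c) this holds because $U_s\to BW_s$ has a homotopy section.

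For an arbitrary action, $\widetilde\Phi_s$ is Čech $\mathbb F_p$-acyclic by Smith theory [Br, III.7]. Let $V$ be a $W_s$-module which is a finite $p$-group. The Cartan–Leray spectral sequence gives
$$H^*(BW_s;V)\cong\check H^*(\widetilde\Phi_s/W_s;V)=\operatorname{colim}_U H^*(U;V),$$
where $U\subset U_s$ runs over neighbourhoods of $\widetilde\Phi_s/W_s$.

The Brown–Comenetz dual $J$ of $D_s\otimes\Lambda$ is bounded above, and its homotopy groups are finite $p$-groups. By the Atiyah–Hirzebruch spectral sequence, $J^*(BW_s)\cong\operatorname{colim}J^*(U)$. In particular $J^*(BW_s)\to J^*(U_s)$ is injective. Pontryagin duality gives surjectivity in homology, which proves the claim.

Atiyah duality identifies the homology of an open subset of $M$ with its compactly supported cohomology, compatibly with inclusions. Thus, with coefficients in $\Lambda$, the section $\sigma$ over $M$ is a sum of sections indexed by $s\in T_0$. The $s$-th is compactly supported in $U_s$ and takes values in $E_s\otimes\Lambda$. It follows that $\sigma'_s$, with coefficients in $\Lambda$, vanishes on $U_s$. Using the claim again, $\sigma'_s\cap[L_s]$ vanishes with coefficients in $\Lambda\otimes\Lambda$.

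For $\Lambda=\mathbb S$ this is (d). For odd $p$, the map $\mathbb S/p^n\to\mathbb S/p^n\otimes\mathbb S/p^n$ is split injective. Hence $\lambda(s,t)$ is divisible by every power of $p$. It lies in a finitely generated group, so Theorem B follows. ∎

Clearly (a) implies (b) and (c). Sections 3–5 prove (d)⇒(a).

## 3. The Poincaré complement

Put $c_s=d-k_s$ and $c=d-k$. The hypothesis of Theorem A gives
$$d\le3c-4,\qquad c\ge4,\qquad k+2\le2c-2 .$$

**Proposition 3.1.** *If all $\lambda(s,t)$ vanish, there is a finite oriented $d$-dimensional Poincaré pair $(Q,\partial Q)$ with $\pi_1Q=\Gamma$ and a homotopy pushout*
$$\begin{array}{ccc}\partial Q=\coprod_{T_0}\partial_sQ&\longrightarrow&Q\\ \downarrow&&\downarrow\\ \coprod_{T_0}BN_s&\longrightarrow&B\Gamma .\end{array}$$
*Here $\partial_sQ\to BN_s$ is an oriented $S^{c_s-1}$-fibration, and the fibre of $\partial_sQ\to BW_s$ is homotopy equivalent to a lens space.*

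We first construct the suspension spectra of the universal covers, and then desuspend them.

### The stable complement

Let $\tau\colon\mathbb S\to B$ be an equivariant map with $B$ $c$-connective. Let $Y(\tau)$ be its fibre, and let $P(\tau)$ be the space of null-homotopies of the underlying map. Thus $P(\tau)$ is the fibre of $\Omega^\infty Y(\tau)\to\Omega^\infty\mathbb S$ over $1$. Adjunction gives a map $\varepsilon$ over $\mathbb S$, and we define $F(\tau)$ by the fibre sequence
$$F(\tau)\to\mathbb S[P(\tau)]\xrightarrow{\ \varepsilon\ }Y(\tau).$$
After forgetting the action, $P(\tau)\simeq\Omega^\infty\Sigma^{-1}B$, and $\varepsilon$ is the sum of $\mathrm{id}_{\mathbb S}$ and the counit. So $P(\tau)$ is $(c-2)$-connected, and $F(\tau)$ is $(2c-2)$-connective by Freudenthal's theorem.

Denote these objects by $Y,P,F$ when $\tau=\sigma$, by $Y_s,P_s,F_s$ when $\tau=e_s$, and by $Y'_s,P'_s,F'_s$ when $\tau=\sigma'_s$. As an $N_s$-space, $P=P_s\times P'_s$.

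Let $R$ be the cofibre of $\mathbb S[T]\to\mathbb S$. The hyperbolic group $\Gamma$ has a cocompact classifying space $\underline E\Gamma$ for proper actions [MS]. Its singular set is a disjoint union of contractible spaces indexed by $T$. Hence $R$ is built from finitely many free $\Gamma$-cells.

Under (2.1), the map $\mathsf H(\sigma\otimes B)$ is the restriction $B^{h\pi}\to\bigoplus_{T_0} B^{hW_s}$. This follows from the definition of $\sigma$ and naturality of cap products. Taking fibres gives
$$\mathsf H(Y\otimes B)\simeq\mathrm{map}_\pi(R,B),\tag{3.1}$$
and this $G$-spectrum is negligible for every $B$.

**Lemma 3.2.** *The integer $c_s$ is even, and $e_s$ restricts to a generator of $H^{c_s}(s;\mathbb Z)\cong\mathbb Z/p$. Both $E_s$ and $L_s$ are orientable. For every $N_s$-spectrum $B$, the $G$-spectra $\mathsf H_s(Y_s\otimes B)$ and $\mathrm{map}_{W_s}(Y_s,B)$ are negligible.*

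*Proof.* Taking $B=\mathbb Z[\Gamma/s]$ in (3.1) shows that the Tate cohomology of $s$ with coefficients in $\mathbb Z\otimes Y$ vanishes. The fibre $\Sigma^{-1}E'_s$ of $Y\to Y_s$ is induced, so the same holds for $\mathbb Z\otimes Y_s$. Thus multiplication by $e_s$ is an isomorphism $\widehat H^0(s;\mathbb Z)\to\widehat H^{c_s}(s;\mathbb Z)$. This proves the first assertion. The generator is $W_s$-invariant and differs from its negative, which gives orientability.

Every generator is the Euler class of a free linear $s$-sphere of dimension $c_s-1$. Hence $\mathbb Z\otimes Y_s$ is $s$-equivalent to the chains of such a sphere. By the Hurewicz theorem, $Y_s$ is built from finitely many free $s$-cells. The last assertion follows because $N_s=W_s\times s$ and $BW_s$ is finite. ∎

For $H\le\Gamma$, write
$$h_j(H;B)=\pi_{j-d}(D\otimes B)_{hH}.$$
This group vanishes if $B$ is $(j+1)$-connective. Negligibility lets us define classes
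$$z_s\in h_{d-1}(N_s;Y_s),\qquad z\in h_d(\Gamma;R)$$
by prescribing their norms. The norm of $z_s$ is the image $\partial[L_s]$ of $[L_s]$ under $E_s\to\Sigma Y_s$. The norm of $z$ is the image of $[M]$ under $\mathbb S\to R$.

**Lemma 3.3.** *The equivariant cohomology of $Y_s$ and of $R$ vanishes above degree $d$, for all coefficient modules. If $B$ is $(k+2)$-connective, evaluation on $z_s$ and on $z$ gives bijections*
$$[Y_s,B]_{N_s}\cong h_{d-1}(N_s;B),\qquad [R,B]_\Gamma\cong h_d(\Gamma;B).$$
*In the second, $z$ may be replaced by any $z'$ with the same Hurewicz image in $h_d(\Gamma;R\otimes\mathbb Z)$.*

*Proof.* By negligibility,
$$\mathrm{map}_{N_s}(Y_s,B)\simeq\mathrm{map}_{W_s}(Y_s,B)_{hG},\qquad\mathrm{map}_\Gamma(R,B)\simeq\mathrm{map}_\pi(R,B)_{hG}.$$
Homotopy orbits preserve connectivity. So the first assertion follows from the evident dimension bounds over $W_s$ and $\pi$.

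For any pairing of $G$-spectra, classes in homotopy orbits satisfy $\mathrm{Nm}(x)\cdot y=x\cdot\mathrm{Nm}(y)$: both sides are the transfer of $x\times y$ from $G\times G$ to the diagonal. The two evaluation maps are therefore obtained by taking homotopy orbits of
$$\mathrm{map}_{W_s}(Y_s,B)\to\mathrm{map}_{W_s}(\Sigma^{-1}E_s,B)\simeq\Sigma\mathsf H_s(B),$$
$$\mathrm{map}_\pi(R,B)\to B^{h\pi}\simeq\mathsf H(B).$$
The fibres are $B^{hW_s}$ and $\Sigma^{-1}\bigoplus_{T_0} B^{hW_s}$. Both are $1$-connective, which gives the bijections.

Evaluation on $z'$ agrees with evaluation on $z$ when $B$ is an Eilenberg–MacLane spectrum. Its source and target are $2$-connective when $B$ is $(d+2)$-connective. Induction on the Postnikov tower shows that its fibre is $1$-connective for every $(k+2)$-connective $B$. ∎

### Removing the desuspension obstruction

Assume from now on that all $\lambda(s,t)$ vanish. By (2.2), each $P'_s$ has a homotopy $N_s$-fixed point $\ell_s$. Such a choice gives a map $i_s=(\mathrm{id},\ell_s)\colon P_s\to P$ and compatible maps $Y_s\to Y$ and $F_s\to F$.

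The choice also identifies the composite $\mathbb S[T]\to\mathbb S\xrightarrow{\sigma}E$ with $\bigoplus_T e_t$. Hence there is a cartesian square
$$\begin{array}{ccc}\bigoplus_{T}Y_t&\longrightarrow&Y\\ \downarrow&&\downarrow\\ \mathbb S[T]&\longrightarrow&\mathbb S\end{array}\tag{3.2}$$
whose horizontal cofibres are $R$. By the octahedral axiom, the composites $\mathbb S\to R\to\Sigma\bigoplus Y_t$ and $\mathbb S\to E\to\Sigma\bigoplus Y_t$ agree up to sign. Applying them to $[M]$, and fixing the sign of $z$ accordingly, gives
$$\partial z=\sum_{T_0}z_s .\tag{3.3}$$
In particular $\sum z_s$ maps to zero in $h_{d-1}(\Gamma;Y)$. The next lemma lifts this relation to $P$.

**Lemma 3.4.** *One can choose the $\ell_s$, and lifts $\hat z_s\in h_{d-1}(N_s;\mathbb S[P_s])$ of the $z_s$, so that $\sum_{T_0}i_s\hat z_s=0$ in $h_{d-1}(\Gamma;\mathbb S[P])$.*

*Proof.* Begin with arbitrary $\ell_s$.

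*Step 1: the homology of $F$.* After forgetting actions, $P$ is the weak product of the $P_t$. Products split stably, and the counit kills the summands with more than one factor. Summands with at least three factors are $(3c-3)$-connective, and $3c-3>d$. So for $j\le d$,
$$\pi_jF=\bigoplus_t\pi_jF_t\ \oplus\bigoplus_{\{t,t'\}}\pi_j(\overline P_t\otimes\overline P_{t'}).\tag{3.4}$$
The summands are included by means of slices $P_t\to P$ and $P_t\times P_{t'}\to P$. These are unique up to homotopy, so $\Gamma$ permutes the summands.

By Lemma 2.1, the action on pairs is free. Choose one pair $\{s,t\}$ in each orbit, with $s\in T_0$. The resulting $\Gamma$-map
$$\bigoplus_{T_0}\mathrm{Ind}_{N_s}^\Gamma F_s\ \oplus\bigoplus_{\text{chosen }\{s,t\}}\mathbb S[\Gamma]\otimes\overline P_s\otimes\overline P_t\longrightarrow F\tag{3.5}$$
is an isomorphism on $\pi_j$, and hence on $h_j(\Gamma;-)$, for $j\le d$.

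*Step 2: lifting the $z_s$.* The obstruction to lifting $z_s$ lies in $h_{d-2}(N_s;F_s)$. By (3.3), the images of these obstructions in $h_{d-2}(\Gamma;F)$ sum to zero. By (3.5), each obstruction vanishes. Choose lifts $\hat z_s$.

By (3.3) again, $\sum i_s\hat z_s$ comes from $h_{d-1}(\Gamma;F)$. Decompose a preimage using (3.5), and subtract its $F_s$-component from $\hat z_s$. Then $\sum i_s\hat z_s$ is the sum of the images of classes
$$y_s\in h_{d-1}(N_s;\overline P_s\otimes\overline{P'_s}).$$
It remains to show that changing $\ell_s$ can change $i_s\hat z_s$ by the image of any class $y$ in this group.

*Step 3: varying $\ell_s$.* For an $N_s$-map $\delta\colon\mathbb S\to\overline{P'_s}$, put
$$v(\delta)=(1\otimes\delta)\hat z_s\in h_{d-1}(N_s;\mathbb S[P_s]\otimes\overline{P'_s})\cong h_{d-1}(N_s;Y_s\otimes\overline{P'_s}).$$
The isomorphism holds because $F_s\otimes\overline{P'_s}$ is $(3c-3)$-connective. On the last group the norm is injective by Lemma 3.2, and $\mathrm{Nm}\,v(\delta)=\partial(\delta\cap[L_s])$.

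The map $\varepsilon$ sends $\overline P_s$ to $\Sigma^{-1}E_s$. So $\mathrm{Nm}((\varepsilon\otimes1)y)$ is an element of $\pi_0\mathsf H_s(E_s\otimes\overline{P'_s})^{hG}$. By (2.1) it equals $\delta\cap[L_s]$ for some $\delta$. For this $\delta$, the class $v(\delta)$ is the image of $y$.

The point $\ell_s$ identifies $P'_s$ equivariantly with $\Omega^\infty\Sigma^{-1}E'_s$. Let $\ell'_s$ be the homotopy fixed point corresponding to $\varepsilon\delta$. Put $\delta'=\mathbb S[\ell'_s]-\mathbb S[\ell_s]$, regarded as a map to $\overline{P'_s}$. Replacing $\ell_s$ by $\ell'_s$ changes $i_s\hat z_s$ by the image of $v(\delta')$.

Since $\varepsilon\delta'=\varepsilon\delta$, the difference $\delta-\delta'$ lifts to $F'_s$. We claim that
$$H^j(N_s;\pi_jF'_s)=0\qquad(j\le d).$$
For $j<2c-2$ the coefficients vanish. Otherwise they have a decomposition (3.4) indexed by $T-\{s\}$, and $s$ permutes its summands freely. The group is then $H^j(W_s;(\pi_jF'_s)^s)$, which vanishes because $j>k$.

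Thus $\delta-\delta'$ factors through the $(d+1)$-connective cover of $F'_s$. Hence $v(\delta')=v(\delta)$, as required. ∎

### Desuspension

Given a map $\mathbb S[A]\to Y$, write $Y/A$ for its cofibre.

**Lemma 3.5.** *Let $A\to P$ be any map of $H$-spaces with $P$ $(c-2)$-connected, and let $\varepsilon\colon\mathbb S[P]\to Y$ have $(2c-2)$-connective fibre $F$. Suppose that $\varepsilon$ has a section $u$ under $\mathbb S[A]$. Suppose also that the equivariant cohomology of $Y/A$ vanishes above degree $n=3c-4$ for all coefficient modules.*

*Then $A\to P$ factors through a simply connected $H$-space $A'$ such that $\mathbb S[A']\to\mathbb S[P]$ is, under $\mathbb S[A]$, an equivalence $\mathbb S[A']\simeq Y$ followed by $u$.*

*Proof.* Starting from $A'=A$, we attach free cells over $P$ and maintain a lift $\mathbb S[A']\to Y$ through $u$. The cofibre of $u$ is $F$, so the lift extends over any cells of dimension at most $2c-3$. Use such cells to make $A'\to P$ $(2c-3)$-connected. Then $A'$ is $(c-2)$-connected and $Y/A'$ is $(2c-2)$-connective.

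By the Blakers–Massey and Freudenthal theorems, the composite
$$\pi_j(P,A')\to\pi_j(P/A')\to\pi_j^S(P/A')$$
is onto for $j\le(2c-3)+(c-2)+1=n$. Given $x\in\pi_j(Y/A')$ with $2c-2\le j\le n$, attach a free cell representing a preimage of $u(x)$. The lift extends over this cell. The cell kills $x$, because $u$ is split injective. The connectivity conditions persist.

In this way we make $Y/A'$ $n$-connective, using cells of dimension less than $n$. Its cohomology still vanishes above degree $n$. So its homology is a projective $\mathbb ZH$-module concentrated in degree $n$. Attach trivial $(n-1)$-cells, possibly infinitely many, to make this module free. Finally, kill a basis by $n$-cells. Then $Y/A'\simeq0$. ∎

### Proof of Proposition 3.1

Choose $\ell_s$ and $\hat z_s$ as in Lemma 3.4.

*The boundary.* The connecting map $Y_s\to\Sigma F_s$ kills $z_s$, so it is null by Lemma 3.3. Hence $\mathbb S[P_s]\to Y_s$ has a section $u_s$. By the same lemma we can adjust it by a map $Y_s\to F_s$ so that $u_sz_s=\hat z_s$.

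Lemma 3.5 with $A=\emptyset$ gives a simply connected $N_s$-space $S_s\to P_s$ realising $u_s$. Since $\mathbb S[S_s]\simeq Y_s$ over $\mathbb S$, the space $S_s$ is a homotopy $(c_s-1)$-sphere with Euler class $e_s$. By Lemma 3.2 and the classification of homotopy lens spaces by their Euler classes, $(S_s)_{hs}$ is homotopy equivalent to a lens space.

*The complement.* Put $A=\coprod_{T_0}\Gamma\times_{N_s}S_s$ and map it to $P$ by the $i_s$. By (3.2) there is a cofibre sequence
$$\mathbb S[P]/A\to R\xrightarrow{\ o\ }\Sigma F .$$
By Lemma 3.4, $\sum z_s$ is the boundary of a class in $h_d(\Gamma;\mathbb S[P]/A)$. Its image $z'\in h_d(\Gamma;R)$ satisfies $oz'=0$.

By (3.3), $z'-z$ comes from $h_d(\Gamma;Y)$. By (3.1),
$$h_d(\Gamma;Y\otimes\mathbb Z)=H^0\big(B\Gamma,\textstyle\coprod BN_s;\mathbb Z\big)=0 .$$
So $z'$ and $z$ have the same Hurewicz image, and Lemma 3.3 gives $o=0$. Thus $\varepsilon$ has a section under $\mathbb S[A]$.

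Lemma 3.5 now gives $A\to\widetilde Q$, with $\widetilde Q$ simply connected and $\mathbb S[\widetilde Q]\simeq Y$. The homotopy pushout of $T\leftarrow A\to\widetilde Q$ is simply connected. It is acyclic by (3.2), and hence contractible. Taking homotopy orbits gives the required square, with $Q=\widetilde Q_{h\Gamma}$ and $\partial Q=A_{h\Gamma}$.

*Finiteness.* Each $\partial_sQ$ fibres over a finite complex with finite fibre, so it is homotopy finite. The chains of $(\widetilde Q,A)$ are those of $R$, so they are equivalent to a finite free complex. Hence $Q$ is homotopy finite by Wall's finiteness theorem.

*Duality.* Let $(C,\partial C)$ be the $G$-cover of $(Q,\partial Q)$. Then $M$ is, up to homotopy, the union of $C$ and the mapping cylinder of the spherical fibration $\partial C\to L$. By (3.3), $[M]$ restricts to a fundamental class of this mapping cylinder.

Since $\pi_1C=\pi$, every local system on $C$ extends to $M$. The five lemma then shows that $(C,\partial C)$ is a Poincaré pair. Its fundamental class is the transfer of the Hurewicz image of $z$. Duality is tested on the common universal cover, so $(Q,\partial Q)$ is a Poincaré pair too. ∎

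## 4. The complement is a manifold

This section is the argument of [Kr, §4 and §6.1], which does not use the bound $(d-2)/2$.

Subgroups of hyperbolic groups satisfy the Farrell–Jones conjecture in $K$- and $L$-theory [BLR, BL]. Combine this with Lemma 2.1(2), the transitivity principle and the Shaneson splitting (see [Lü]), and the vanishing of $NK_i(\mathbb ZC_p)$ for $i\le0$ [BM]. We obtain:

**(FJ)** *For $H\le\Gamma$, assembly from the family of finite subgroups is an isomorphism onto $L^{\langle-\infty\rangle}_*(\mathbb ZH)$, and onto $K_i(\mathbb ZH)$ for $i\le0$.*

We also use Ranicki's total surgery obstruction [Ra, §17]. For a finite oriented Poincaré pair of dimension $d\ge6$, it lies in the relative group $\mathcal S_d$ of the assembly map from $\mathbb L\langle1\rangle$-homology to $L^h$-theory. It vanishes exactly when the pair is homotopy equivalent to a compact manifold pair. It is compatible with finite covers and with Poincaré bordism; see [Kr, §3.4] and [DL, Theorem 6.3].

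**Proposition 4.1.** *The pair $(Q,\partial Q)$ is homotopy equivalent to a compact manifold pair $(V,\partial V)$.*

*Proof.* Checking fixed sets shows that $\underline E\Gamma$ is the equivariant homotopy pushout of
$$\coprod\Gamma\times_{N_s}\underline EN_s\longleftarrow\coprod\Gamma\times_{N_s}EN_s\longrightarrow E\Gamma .$$
By (FJ) and excision, $\bigoplus\widetilde K_i(\mathbb ZN_s)\cong\widetilde K_i(\mathbb Z\Gamma)$ for $i\le0$. For the same reasons, assembly is an isomorphism
$$H_*(Q,\partial Q;\mathbb L)=H_*\big(B\Gamma,\textstyle\coprod BN_s;\mathbb L\big)\cong L_*^{\langle-\infty\rangle}(Q,\partial Q).$$
The $K$-theory statement and the Rothenberg sequences allow the decoration to be changed to $h$. Consequently
$$\mathcal S_d(Q,\partial Q)\cong H_d(Q,\partial Q;\mathbb L/\mathbb L\langle1\rangle)=H_d(Q,\partial Q;L_0(\mathbb Z))\cong\mathbb Z .$$

The same computation holds for $(C,\partial C)$, whose fundamental groups are torsion-free. The transfer $\mathcal S_d(Q,\partial Q)\to\mathcal S_d(C,\partial C)$ is the transfer on top homology, so it is injective.

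The obstruction of $(C,\partial C)$ is the image of the obstruction of $M$ under $\mathcal S_d(M)\to\mathcal S_d(M,L)\cong\mathcal S_d(C,\partial C)$. It vanishes because $M$ is a manifold. Hence the obstruction of $(Q,\partial Q)$ vanishes. ∎

## 5. Attaching the fixed set

Fix $s\in T_0$. Until the end of the proof of Proposition 5.1, write $L$, $W$, $N=W\times G$ and $c$ for $L_s$, $W_s$, $N_s$ and $c_s$. Let $\mathcal E\to L$ be a Hurewicz fibration modelling $\partial_sQ\to BW$. Let $B\simeq\mathcal E$ be the corresponding component of $\partial V$.

**Proposition 5.1.** *The $G$-cover of $B$ bounds a compact $G$-manifold $U$ with $U^G=L$. The inclusion $L\subset U$ is a homotopy equivalence, and $\partial U\to U$ induces the identity of $W$ on fundamental groups.*

We use two established theorems.

**Bounded surgery** ([FP]; with group actions, [HP1]). Let a discrete group $N$ act isometrically on a proper metric space $Z$. Let $\mathcal C_{Z,N}$ be the category of locally finite free $\mathbb ZN$-modules over $Z$ and bounded morphisms. Let $(X,\partial X)\to Z$ be a free $N$-CW pair which is an oriented bounded Poincaré pair of dimension $d\ge5$. Assume that $X\to Z$ is boundedly $(-1)$-, $0$- and $1$-connected.

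Consider a proper degree-one normal map to $(X,\partial X)/N$ that is a bounded homotopy equivalence on the boundary. Its quadratic kernel defines a class in $L^h_d(\mathcal C_{Z,N})$. If this class vanishes, the map is normally bordant relative to the boundary to a bounded homotopy equivalence.

**Manifold recognition** (Quinn [Qu] and Edwards [Da]). A connected ENR homology manifold of dimension at least five is a manifold if it has the disjoint discs property and contains a nonempty open subset that is a manifold.

*Proof of Proposition 5.1.* Put $Z=\widetilde L\times[0,\infty)$, with $N$ acting through $W$. Give $\widetilde L$ a proper invariant metric $\rho$.

Call a morphism or homotopy over $Z$ *controlled* if it moves both coordinates by a bounded amount and its displacement in $\widetilde L$ tends uniformly to zero as the second coordinate tends to infinity. This does not depend on $\rho$. Let $\mathcal O(L)$ be the category of locally finite free $\mathbb ZN$-modules over $Z$ and controlled morphisms.

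*Step 1: $L^h_*(\mathcal O(L))=0$.* Choose a homotopy equivalence from $L$ to a finite polyhedron, and combine it with an embedding of $L$ in a cube. This exhibits $L$ as a strong deformation retract of a finite polyhedron $K$. Then $\mathcal O(L)$ is a retract of $\mathcal O(K)$.

The latter is the usual obstruction category. Its nonconnective $K$-groups and its $L^{\langle-\infty\rangle}$-groups are the relative groups of the assembly maps for $K=BW$ with coefficient ring $\mathbb ZG$ [HP2, BLR, BL]. These are the assembly maps in (FJ) for $H=N$. Hence $K_i(\mathcal O(K))=0$ for $i\le0$, and $L_*^{\langle-\infty\rangle}(\mathcal O(K))=0$. The Rothenberg sequences give the claim.

*Step 2: a controlled Poincaré pair.* Choose polyhedral neighbourhoods $K=K_1\supset K_2\supset\cdots$ with intersection $L$, such that the deformation retraction moves $K_{i+1}$ within $K_i$. The telescope $\bigcup_iK_i\times[0,i]$ is controlled homotopy equivalent to $L\times[0,\infty)$.

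Triangulate the telescope with mesh tending to zero at infinity, and pull $\mathcal E$ back to it. By induction on skeleta, model the pullback by attaching over each simplex the product of that simplex with a lens space. Passing to universal covers gives a locally finite, finite-dimensional free $N$-CW pair $(X,\partial X)$. It is controlled equivalent to $\widetilde{\mathcal E}\times([0,\infty),0)$.

The latter is an oriented $S^{c-1}$-fibration over the homology manifold $Z$. For every open $O\subset Z$, duality in $O$ and the Gysin sequence show that cap product with the fundamental class is an isomorphism over $O$. Here cohomology is taken relative to the boundary, with supports lying over compact subsets of $O$.

Transport this to $X$. It says that every cycle in the mapping cone of the cellular cap product bounds within a controlled neighbourhood of its support. Induction on degree, using a $\mathbb ZN$-basis, gives a controlled contraction of that cone. So $(X,\partial X)$ is a controlled Poincaré pair.

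The equivalence $B\simeq\mathcal E$ gives a proper degree-one map
$$B\times[0,\infty)\to X/N .$$
It is an ordinary homotopy equivalence, so it is covered by a map of normal bundles. On the compact boundary it is a controlled equivalence.

*Step 3: surgery.* We express control in terms of bounded metrics.

Choose a basis $\Omega_1\supset\Omega_2\supset\cdots$ of symmetric neighbourhoods of the diagonal of $L$ with $\Omega_{i+1}^3\subset\Omega_i$. By local contractibility we may require every $\Omega_{i+1}$-small set to contract within an $\Omega_i$-small set. Frink's metrisation lemma then gives a metric in which small sets contract within sets of proportionally bounded diameter. Take $\rho$ to agree locally with this metric.

For an unbounded nondecreasing Lipschitz function $\phi\ge1$, define a metric on $Z$ by
$$d_\phi\big((x,a),(y,b)\big)=\inf_{r\ge0}\big(|a-r|+\phi(r)\rho(x,y)+|r-b|\big).$$
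A family of pairs is $d_\phi$-bounded exactly when $|a-b|$ and $\phi(a)\rho(x,y)$ are bounded. Thus $\mathcal O(L)$ is the filtered union of the bounded categories for these metrics, as $\phi$ grows more slowly.

Each $(Z,d_\phi)$ is uniformly contractible. At large heights this follows from the choice of $\rho$. At bounded heights it follows because $\widetilde L$ is contractible and cocompact.

For sufficiently slow $\phi$, all the data of Step 2 are bounded. The connectivity hypotheses hold because $S^{c-1}$ is simply connected. Since $L$-theory commutes with filtered colimits, Step 1 shows that the surgery obstruction vanishes once $\phi$ is slow enough.

Bounded surgery now gives a manifold $V_1$ with boundary $B$ and a controlled homotopy equivalence $V_1\to\mathcal E\times[0,\infty)$.

*Step 4: compactification.* Let $\widehat V_1$ be the $G$-cover of $V_1$. It has a proper invariant control map to $L\times[0,\infty)$.

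Give $U=\widehat V_1\sqcup L$ the teardrop topology. This is the coarsest topology in which $\widehat V_1$ is an open subspace and the map $U\to L\times[0,\infty]$, extended by $x\mapsto(x,\infty)$ on $L$, is continuous. The space $U$ is compact and metrisable. It is finite-dimensional by the countable sum theorem. The group $G$ acts on it with fixed set $L$.

Form $U_0$ in the same way from the $G$-cover of $\mathcal E\times[0,\infty)$. The controlled equivalence, its inverse and the homotopies extend continuously by the identity on $L$, and they preserve the complement of $L$. Over a small open set $O\subset L$, fibre homotopy triviality gives an equivalence of the same kind between $U_0$ and the product of $O$ with a $c$-disc.

It follows that $L\subset U$ is a homotopy equivalence. It also follows that, at points of $L$:

- $U$ is locally contractible;
- $U$ has the local homology of $\mathbb R^d$;
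- $U-L$ is dense, locally connected and locally simply connected, since $c\ge3$.

Thus the interior of $U$ is an ENR homology manifold, and maps of $2$-discs into it can be approximated by maps missing $L$. General position in $U-L$ gives the disjoint discs property. By the recognition theorem, $U$ is a manifold. ∎

**Proof of (d)⇒(a).** Glue the manifolds $U$, one for each $s\in T_0$, to the $G$-cover of $V$. The result is a closed $G$-manifold $M'$ with fixed set $L=\coprod L_s$.

By the pushout in Proposition 3.1, $M'_{hG}\simeq B\Gamma$ over $BG$. So $M'$ is aspherical with fundamental group $\pi$, and its action induces the given extension. Moreover, $L\to(M')^{hG}$ is the given equivalence.

The Borel conjecture holds for hyperbolic groups in dimensions at least five [BL]. It supplies a homeomorphism $M'\cong M$ inducing the identity of $\pi$. This proves Theorem A, and the Corollary follows from Theorems A and B. ∎

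## 6. Proof of Theorem C

Let $d=2k$ with $k\ge4$ even. We construct an example with $\lambda(s,t)=\pm1$.

### A hyperbolic manifold of dimension $2k-1$

Let $\zeta=e^{2\pi i/p}$. Choose a totally real number field other than $\mathbb Q$ containing $\zeta+\zeta^{-1}$. Choose an algebraic integer $\theta$ in it which is positive at exactly one real place. The form
$$\sum_{i=1}^{k/2}\big(x_i^2+(\zeta+\zeta^{-1})x_iy_i+y_i^2\big)+w_1^2+\dots+w_{k-1}^2-\theta w_k^2$$
has signature $(2k-1,1)$ at that place and is definite at the others. Its integral isometries in the identity component form a cocompact lattice in $\mathrm{Isom}^+(\mathbb H^{2k-1})$. Multiplying each $x_i+\zeta y_i$ by $\zeta$ defines an element $g$ of order $p$ with fixed set $\mathbb H^{k-1}$.

Let $\pi'$ be a torsion-free principal congruence subgroup of prime level $q>\max(p,2k)$. Put $\Gamma'=\pi'\langle g\rangle$. Every $h\in\Gamma'$ of order $p$ is congruent to a nontrivial power of $g$. So the projector $\frac1p\sum_j h^j$ has trace congruent to $k$ modulo $q$, and therefore has rank $k$.

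Thus every subgroup $u\le\Gamma'$ of order $p$ has fixed set $\Phi_u\cong\mathbb H^{k-1}$. Choose two distinct such subgroups $s,t$; they exist because $\langle g\rangle$ is not normal. The group $G=\Gamma'/\pi'$ acts on $X_0=\mathbb H^{2k-1}/\pi'$.

### Surgery on a Hopf link

Let $\alpha,\beta\subset\mathbb H^{2k-1}$ be small meridian $(k-1)$-spheres of $\Phi_s$ and $\Phi_t$. Perturb them so that they embed disjointly in the quotient of the free part by $\Gamma'$. Then
$$\mathrm{lk}(\alpha,\Phi_u)=\pm\delta_{u,s},\qquad\mathrm{lk}(\beta,\Phi_u)=\pm\delta_{u,t}.\tag{6.1}$$

Linking of $(k-1)$-spheres is symmetric because $k$ is even. Only finitely many translates of $\alpha$ or $\beta$ link $\alpha$ or $\beta$. We adjust these linking numbers by equivariant tubing.

- Tubing $\alpha$ to a small meridian of $\gamma\beta$ changes $\mathrm{lk}(\alpha,\gamma\beta)$ by $\pm1$.
- For $\gamma\ne1$, tubing $\alpha$ to a small meridian of $\gamma\alpha$ changes $\mathrm{lk}(\alpha,\gamma\alpha)=\mathrm{lk}(\alpha,\gamma^{-1}\alpha)$ by $\pm1$, because $\gamma\ne\gamma^{-1}$. The same applies to $\beta$.

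These moves preserve the other linking numbers and (6.1). Each sphere is individually unknotted, by the Whitney–Wu theorem for $S^{k-1}\subset\mathbb R^{2k-1}$. So each has a framing of self-linking zero. We may therefore arrange, for all $\gamma\in\Gamma'$, that
$$\mathrm{lk}(\alpha,\gamma\alpha)=\mathrm{lk}(\beta,\gamma\beta)=0,\qquad\mathrm{lk}(\alpha,\gamma\beta)=\delta_{\gamma,1}.\tag{6.2}$$

Attach $k$-handles equivariantly along these framed spheres. This gives a smooth $G$-cobordism $Z$ from $X_0$ to a manifold $X_1$, with $Z^G=X_0^G\times I$. All three manifolds have fundamental group $\pi'$.

The universal cover $\widetilde Z$ is homotopy equivalent to a wedge of $k$-spheres. The module $H_k(\widetilde Z)$ is $\mathbb Z\Gamma'$-free on the classes $a,b$ of the two handles. By (6.2) its intersection form is hyperbolic, so $H_k(\widetilde Z)\to H_k(\widetilde Z,\widetilde X_1)$ is an isomorphism. Hence $\widetilde X_1$ is contractible. By [BL], there is a homeomorphism $X_1\cong X_0$, not required to be equivariant, that induces the identity of $\pi'$.

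### Closing up

Triangulate $Z$ equivariantly, and let $Z^h$ be its relative strict hyperbolization [CD, Be]. By [Be, Theorem 1.1 and §4]:

- $Z^h$ is a compact oriented aspherical PL manifold with $\pi_1$-injective boundary $\partial Z$;
- $\pi_1Z^h$ is hyperbolic relative to its two boundary subgroups;
- coning off the boundary components of its universal cover gives a complete CAT($-1$) space.

The construction cones off the boundary components of $Z$ and folds the barycentric subdivision onto a simplex. It then pulls back a fixed hyperbolized simplex and removes neighbourhoods of the cone points. The folding is $G$-invariant. So $G$ acts isometrically on $Z^h$, extending the action on $\partial Z$. The fixed set is the part lying over the coned-off $Z^G$. Since hyperbolization preserves links, it is a PL $k$-manifold with boundary $\partial Z^G$.

Define two closed oriented manifolds
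$$M^+=Z\cup_\partial(-Z^h),\qquad M=(-Z^h)/(X_1\cong X_0).$$
The group $G$ acts on $M^+$, and $M$ is aspherical. Collapsing $Z$ to $X_0$ gives a degree-one map $f\colon M^+\to M$ which is an isomorphism on fundamental groups.

This group $\pi$ is an HNN extension of $\pi_1Z^h$ identifying its two peripheral subgroups. By Dahmani's combination theorem [Dah], it is hyperbolic relative to $\pi'$. Since $\pi'$ is hyperbolic, so is $\pi$.

Let $\Gamma\supset\Gamma'$ be the group of lifts of $G$ to $\widetilde M^+$. This space is a tree of copies of $\widetilde Z$ and $\widetilde{Z^h}$. A subgroup $u$ of order $p$ fixes a nonempty subtree. In each copy of $\widetilde X_i$ or $\widetilde Z$ that it preserves, its fixed set is a copy of $\mathbb H^{k-1}$ or $\mathbb H^{k-1}\times I$.

In a preserved copy of $\widetilde{Z^h}$ its fixed set is also contractible. Indeed, its fixed set in the coned-off CAT($-1$) space is nonempty and convex, and the two fixed sets differ only by cones on contractible boundary components.

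Thus $(\widetilde M^+)^u$ is a contractible $k$-manifold on which $W_u$ acts freely and cocompactly. In particular $W_u\ne\pi$ for every $u$, so $G\to\mathrm{Out}(\pi)$ is injective. Moreover $M^{hG}\simeq(M^+)^G$, which is a closed PL $k$-manifold. It is orientable because $p$ is odd.

### The linking invariant

Let $x_u\in H_k(\widetilde M^+/W_u)$ be the fundamental class of $(\widetilde M^+)^u/W_u$. We regard such classes as locally finite cycles in the universal cover. For distinct subgroups these cycles meet in compact sets, by Lemma 2.1(3), so their intersection numbers are defined.

The space $\widetilde M^+$ is $(k-1)$-connected. The module $H_k(\widetilde M^+)$ is $\mathbb Z\Gamma$-free on $a,b$, with the hyperbolic form.

Let $f^!$ be the Poincaré duality section of $f_*$, and put $\kappa_u=x_u-f^!f_*x_u$. This class lies in the kernel of $f_*$, which is the image of $H_k(\widetilde M^+)$. The image of $f^!$ is orthogonal to the kernel of $f_*$, and $f^!$ preserves intersection numbers. Consequently, as a locally finite class,
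$$\kappa_u=\sum_{\gamma\in\Gamma}\big((x_u\cdot\gamma b)\,\gamma a+(x_u\cdot\gamma a)\,\gamma b\big).$$

By (6.1), $x_u\cdot\gamma a$ is $\pm1$ if $u=\gamma s\gamma^{-1}$ and is zero otherwise. The same holds with $b,t$ in place of $a,s$. Now
$$\kappa_s\cdot\kappa_t=\sum_\gamma\big((x_s\cdot\gamma a)(x_t\cdot\gamma b)+(x_s\cdot\gamma b)(x_t\cdot\gamma a)\big).$$
Only elements stabilising $\{s,t\}$ contribute. By Lemma 2.1(3) this leaves $\gamma=1$, so $\kappa_s\cdot\kappa_t=\pm1$.

The fixed sets of $s$ and $t$ are disjoint. Therefore
$$0=x_s\cdot x_t=f_*x_s\cdot f_*x_t+\kappa_s\cdot\kappa_t .$$
The first term on the right is $\pm\lambda(s,t)$. Hence $\lambda(s,t)=\pm1$, and Theorem B shows that no action on $M$ realises $G$.

Finally, suppose $\Gamma$ acted properly and cocompactly on a contractible manifold without boundary. The quotient by $\pi$ would be a closed aspherical $G$-manifold. By [BL] it would be homeomorphic to $M$, compatibly with fundamental groups. This would realise $G$, a contradiction. ∎
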